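\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{On partitions of sets with small algebra norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $G$ is a finite Abelian group of bounded exponent, $M\geq 2$ is an integer, and $A \subset G$ has $\|1_A\|_{A(G)}\leq M$, then $A$ can be partitioned into at most $M$ sets, each with doubling constant at most $M^{O(\log M)}$. For these groups this proves a conjecture of Sanders up to the logarithm in the exponent. We also show that a finite subset of $\Z^d$ with algebra norm at most $M$ is covered by $M^{O(\log M)}$ affine subspaces of dimension $O(\log^2M)$.
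\end{abstract}

\maketitle

\section{Introduction}

Cohen's idempotent theorem \cite{coh1} was made quantitative by Green and Sanders \cite{gs1,gs2}, and in \cite{san2} Sanders used a result of this kind to study homomorphisms between group algebras. He suggested that a softer description of sets with small algebra norm would serve the same purpose, and conjectured that this description holds with polynomial rather than exponential bounds. In this paper we obtain it with quasi-polynomial bounds in groups of bounded exponent, which are the groups to which it was to be applied.

Suppose that $G$ is a finite Abelian group or $\Z^d$, and give its dual $\wh{G}$ the Haar probability measure $d\gamma$. The \textbf{algebra norm} of a finitely supported function $f:G \rightarrow \C$ is
\begin{equation*}
\|f\|_{A(G)}:=\int{|\wh{f}(\gamma)|d\gamma}, \text{ where } \wh{f}(\gamma):=\sum_{x \in G}{f(x)\overline{\gamma(x)}}.
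\end{equation*}
For finite $G$ this is the sum of the moduli of the coefficients of $f$ as a linear combination of characters, and it is also known as the spectral norm. It is submultiplicative, it dominates the uniform norm, and the indicator function of a finite coset has norm $1$. Throughout the paper $M$ and $q$ are integers greater than $1$.

\begin{conjecture}[Sanders, {\cite[concluding conjecture]{san2}}]\label{conj}
Every subset $A$ of a finite Abelian group $G$ with $\|1_A\|_{A(G)}\leq M$ has a partition into $M^{O(1)}$ sets $A_i$, each of which satisfies $|A_i+A_i| \leq M^{O(1)}|A_i|$.
\end{conjecture}

Our main result is the following.

\begin{theorem}\label{thm.main}
Suppose that $G$ is a finite Abelian group of exponent dividing $q$, and $A \subset G$ has $\|1_A\|_{A(G)} \leq M$. Then $A$ has a partition into at most $M$ sets $A_i$, each of which satisfies
\begin{equation*}
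|A_i+A_i| \leq M^{O_q(\log M)}|A_i|.
\end{equation*}
\end{theorem}

The quantitative idempotent theorem writes $1_A$ as a signed sum of $\exp(M^{4+o(1)})$ indicator functions of cosets \cite{san3}, or $\exp(M^{3+o(1)})$ when $q=2$ \cite{san1}. We know of no bound in the literature for Conjecture \ref{conj} that is smaller than exponential in a power of $M$, even when $q=2$. It is easy to find \emph{one} large subset of $A$ with doubling $M^{O(1)}$, using H\"older's inequality and the Balog-Szemer\'edi-Gowers Theorem. The difficulty is in reaching the rest of $A$: it may have parts of wildly different sizes, and each time we discard a coset our bound on the norm doubles.

The number of parts in Theorem \ref{thm.main} cannot be reduced. Indeed, let $Z$ be a large group of exponent $q$, let $z_1,\dots,z_M \in Z$ be distinct, and let $W_i \subset Z \times Z^M$ be the product of $\{z_i\}$ and the $i$th coordinate axis of $Z^M$. The union of these $M$ disjoint cosets has algebra norm at most $M$. In a partition of it into fewer than $M$ sets, some part contains at least $|Z|/M$ points from each of two of the cosets, and so has doubling at least $|Z|/M^3$.

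On the other hand the theorem falls short of Conjecture \ref{conj} in two respects: there is a logarithm in the exponent, and the implied constant depends (polynomially) on $q$. The conjecture as stated remains open.

We shall deduce Theorem \ref{thm.main} from a more structural statement.

\begin{theorem}\label{thm.cover}
Suppose that $G$ is a finite Abelian group of exponent dividing $q$, and $A \subset G$ has $\|1_A\|_{A(G)} \leq M$. Then there are subgroups $U_1,\dots,U_l$ of $G$, with $l \leq M$, such that
\begin{enumerate}
\item $A$ has density at least $M^{-O_q(1)}$ on some coset of $U_i$, for each $i$; and
\item $A$ is covered by $M^{O_q(\log M)}$ cosets of the subgroups $U_1,\dots,U_l$.
\end{enumerate}
\end{theorem}

This gives a quantitative counterpart of Cohen's theorem \cite{coh2} that homomorphisms of group algebras are piecewise affine. Suppose that $G$ and $H$ are finite Abelian groups and $T:L_1(H) \rightarrow L_1(G)$ is a homomorphism of convolution algebras. Then there is a set $\Sigma \subset \wh{G}$ and a map $\phi:\Sigma \rightarrow \wh{H}$, said to \textbf{induce} $T$, such that $\wh{Tf}=\wh{f}\circ \phi$ on $\Sigma$ and $\wh{Tf}=0$ elsewhere. A map from a subset of $\wh{G}$ to $\wh{H}$ is \textbf{affine} if its graph is a coset in $\wh{G}\times \wh{H}$.

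\begin{corollary}\label{cor.hom}
Suppose that $G$ and $H$ are finite Abelian groups of exponent dividing $q$, and $\phi:\Sigma \rightarrow \wh{H}$ induces a homomorphism $L_1(H) \rightarrow L_1(G)$ of norm at most $M$. Then $\Sigma$ has a partition into $M^{O_q(\log M)}$ sets, on each of which $\phi$ is the restriction of an affine map.
\end{corollary}

The proof of Theorem \ref{thm.cover} starts from the fact that, since $1_A^2=1_A$, the function $|\wh{1_A}|$ is at most its own convolution square. We deduce that $A$ lies in a set $S$ which retains a polynomial proportion of the fourfold sums and differences from each of its subsets, however small. Beginning with any subset of $A$ we can therefore add, restrict to $S$, and repeat, at a cost of $M^{O_q(1)}$ each time. Using the polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2} we show that $O_q(\log\log |G|)$ rounds fill a polynomial proportion of a coset, and a separate argument reduces to the case $\log |G| \leq M^{O_q(1)}$.

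What emerges is a family of subgroups $V$ for which $1_A \ast m_V$ has large algebra norm, where $m_V$ is the uniform probability measure on $V$. To see that $A$ is really dense on a coset of such a subgroup we need the next result, in which the exponent plays no role.

\begin{theorem}\label{thm.av}
Suppose that $G$ is a finite Abelian group; $A \subset G$ has $\|1_A\|_{A(G)} \leq M$; and $V$ is a subgroup of $G$. Then
\begin{equation*}
\|1_A \ast m_V\|_{A(G)} \leq M^{O(\log M)}\|1_A \ast m_V\|_\infty^{1/2}.
\end{equation*}
\end{theorem}

The method also applies to torsion-free groups, where the study of sets with small algebra norm is known as the inverse Littlewood problem; see \cite{blogre} for a recent account, and \cite{pet,han} for the role of dimension.

\begin{theorem}\label{thm.lat}
Suppose that $A \subset \Z^d$ is finite with $\|1_A\|_{A(\Z^d)} \leq M$. Then $A$ is covered by $M^{O(\log M)}$ affine subspaces, each of dimension $O(\log^2M)$.
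\end{theorem}

The constants here are absolute. For comparison, Rudin's inequality and the solution of Littlewood's conjecture place $A$ in a single subspace of dimension $O(M^3)$ (compare \cite[\S5]{bed}). The dimension in Theorem \ref{thm.lat} cannot be made $o(\log M/\log\log M)$: the box $\{1,\dots,N\}^d$ has norm at most $(O(\log N))^d$ and is not covered by fewer than $N$ proper affine subspaces, and we may take $\log N$ to be about $\log^3M$.

The results that we quote are stated where they are first needed. Logarithms are to base $2$, and we assume from now on that $A$ is non-empty.

\section{The combinatorial ingredients}\label{sec.comb}

Convolutions of functions on a discrete group, and the norms $\|\cdot\|_p$, are taken with respect to counting measure, and we write $w(X):=\sum_{x \in X}{w(x)}$. A \textbf{probability measure} on $G$ is a finitely supported non-negative function $\mu$ with $\mu(G)=1$, and $\mu(\cdot\,|\,X)$ is its normalised restriction to $X$. We put $\tilde{\mu}(x):=\mu(-x)$ and, for a subgroup $U$,
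\begin{equation*}
\mu^{(4)}:=\mu \ast \mu \ast \tilde{\mu}\ast \tilde{\mu} \quad\text{and}\quad \|\mu\|_U:=\max_{x \in G}{\mu(x+U)}.
\end{equation*}
If $\bar{\mu}$ is the push-forward of $\mu$ to $G/U$ then $\bar{\mu}^{(4)}$ attains its maximum at $0$, and so
\begin{equation}\label{eqn.quot}
\|\mu^{(4)}\|_U=\|\bar{\mu}\ast \bar{\mu}\|_2^2 \leq \|\bar{\mu}\|_2^2 \leq \|\mu\|_U.
\end{equation}

For $K \geq 2$ we say that a finite set $S$ is \textbf{$K$-closed} if $\mu^{(4)}(S) \geq 1/K$ for \emph{every} probability measure $\mu$ supported on $S$. The following proposition is common to the proofs of Theorems \ref{thm.cover} and \ref{thm.lat}. Here and later $\nu$ is the measure $|\wh{1_A}(\gamma)|d\gamma$ on $\wh{G}$, which is symmetric and has mass $\|1_A\|_{A(G)}$.

\begin{proposition}\label{prop.closed}
Suppose that $G$ is a finite Abelian group or $\Z^d$, and $A \subset G$ is finite with $\|1_A\|_{A(G)} \leq M$. Then there is an $M^{40}$-closed set $S \supset A$ with $|S| \leq (M^2+1)|A|$, such that every probability measure $\mu$ on $G$ has
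\begin{equation}\label{eqn.S}
\mu(S) \leq 2M^2\int{|\wh{\mu}|d(\nu \ast \nu)}.
\end{equation}
\end{proposition}

\begin{proof}
For each $r\geq 1$ we have $1_A=1_A^r$, and so $\nu \leq \nu^{\ast r}$, the $r$-fold convolution of $\nu$. In particular
\begin{equation*}
\nu \leq \nu \ast \nu \leq \nu^{\ast 10}\ast \nu^{\ast 10}=\nu^{\ast 20}.
\end{equation*}
Let $\kappa(x):=\int{\gamma(x)d\nu(\gamma)}$, which is real and has modulus at most $M$, and put
\begin{equation*}
S:=A \cup \{x \in G:|\kappa(x)| \geq 1/M\}.
\end{equation*}
Parseval's theorem gives $\|\kappa\|_2^2=|A|$, and hence the bound on $|S|$. We have $1_S \leq M^2(1_A+\kappa^2)$, and the sums of $1_A$ and of $\kappa^2$ against $\mu$ are at most $\int{|\wh{\mu}|d\nu}$ and $\int{|\wh{\mu}|d(\nu\ast \nu)}$ respectively. This gives (\ref{eqn.S}).

Now suppose that $\mu$ is supported on $S$. Since $\nu \ast \nu$ has mass at most $M^2$, H\"older's inequality and (\ref{eqn.S}) give
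\begin{equation*}
\sum_{x}{\kappa(x)^{20}\mu^{(4)}(x)}=\int{|\wh{\mu}|^4d\nu^{\ast 20}} \geq \int{|\wh{\mu}|^4d(\nu\ast \nu)} \geq \frac{(2M^2)^{-4}}{M^6}\geq M^{-18}.
\end{equation*}
The left hand side is at most $M^{-20}+M^{20}\mu^{(4)}(S)$, and so $\mu^{(4)}(S) \geq M^{-40}$.
\end{proof}

To analyse closed sets we use two results on sumsets.

\begin{theorem}[Balog-Szemer\'edi-Gowers, {\cite[\S2.5]{taovu}}]\label{thm.bsg}
Suppose that $K \geq 2$ and $X$ is a finite non-empty subset of an Abelian group with $\|1_X \ast 1_X\|_2^2 \geq |X|^3/K$. Then some $X' \subset X$ has $|X'| \geq K^{-O(1)}|X|$ and $|X'+X'| \leq K^{O(1)}|X'|$.
\end{theorem}

\begin{theorem}[Gowers, Green, Manners and Tao]\label{thm.pfr}
Suppose that $K \geq 2$ and $X$ is a finite non-empty subset of an Abelian group $Z$ with $|X+X| \leq K|X|$.
\begin{enumerate}
\item \textup{\cite[Theorem 1.1]{ggmt2}} If $Z$ has exponent dividing $q$ then $X$ is covered by $K^{O(q^3)}$ cosets of a subgroup of size at most $|X|$.
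\item \textup{\cite[\S1]{ggmt1}, \cite{gmt}} If $Z=\Z^d$ then some affine subspace of dimension $O(\log K)$ contains at least $K^{-O(1)}|X|$ points of $X$.
\end{enumerate}
\end{theorem}

We combine them by a standard truncation, as in the flattening lemma of Bourgain and Gamburd \cite{bougam}.

\begin{lemma}\label{lem.flat}
Suppose that $\mu$ is a probability measure on an Abelian group $Z$, and $N>0$ and $L \geq 2$ are such that $\|\mu\|_2^2 \leq 1/N$ and $\|\mu \ast \mu\|_2^2 \geq 1/(LN)$.
\begin{enumerate}
\item If $Z$ has exponent dividing $q$ then there is a coset $W$ with $|W| \leq L^7N$ and $\mu(W) \geq L^{-C_q}$, where $1 \leq C_q=O(q^3)$.
\item If $Z=\Z^d$ then there is an affine subspace $W$ with $\dim W \leq C\log L$ and $\mu(W) \geq L^{-C}$, where $C\geq 1$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the set where $1/(64LN) \leq \mu \leq 8L/N$. Write $\mu=\mu_1+\mu_2+\mu_3$, where $\mu_1:=1_X\mu$, and $\mu_2$ and $\mu_3$ carry the smaller and the larger values respectively. Then $\|\mu_2\|_2^2 \leq 1/(64LN)$ and $\|\mu_3\|_1 \leq 1/(8L)$. Since $\mu \ast \mu \leq \mu_1 \ast \mu_1+2\mu \ast (\mu_2+\mu_3)$, Young's inequality gives
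\begin{equation*}
\|\mu_1 \ast \mu_1\|_2 \geq (LN)^{-1/2}-2\|\mu_2\|_2-2\|\mu\|_2\|\mu_3\|_1 \geq \tfrac{1}{2}(LN)^{-1/2}.
\end{equation*}
It follows that $|X|^3 \geq \|1_X \ast 1_X\|_2^2 \geq L^{-O(1)}N^3$, while $|X| \leq 64LN \leq L^7N$. By Theorem \ref{thm.bsg} there is $X' \subset X$ with $|X'| \geq L^{-O(1)}N$ and $|X'+X'| \leq L^{O(1)}|X'|$. Each point of $X'$ has mass at least $L^{-7}/N$, and so both parts follow on applying Theorem \ref{thm.pfr} to $X'$.
\end{proof}

For the rest of this section $G$ is finite, of exponent dividing $q$, and $\epsilon:=1/(C_q+7)$. For $0<\lambda \leq 1$ we say that a probability measure $\mu$ is \textbf{$\lambda$-spread} on a coset $W$ if it is supported on $W$ and $\mu(W') \leq (|W'|/|W|)^\lambda$ for every coset $W' \subset W$.

\begin{lemma}\label{lem.spread}
Suppose that $\mu$ is $\lambda$-spread on a coset of $V$, and $U \leq V$ has $\|\mu\|_U \leq \Delta/[V:U]$. Then $\|\mu^{(4)}\|_U \leq 2\Delta^{1-\epsilon\lambda}/[V:U]$.
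\end{lemma}

\begin{proof}
After a translation we may suppose that $\mu$ is supported on $V$. Put $N:=[V:U]/\Delta$ and define $L$ by $\|\mu^{(4)}\|_U=2/(LN)$. By (\ref{eqn.quot}) we have $L \geq 2$, and Lemma \ref{lem.flat} applies to the push-forward $\bar{\mu}$ of $\mu$ to $V/U$. It gives a coset $W \subset V/U$ with
\begin{equation*}
L^{-C_q} \leq \bar{\mu}(W) \leq \left(\frac{L^7N}{[V:U]}\right)^\lambda \leq L^7\Delta^{-\lambda}.
\end{equation*}
Hence $L \geq \Delta^{\epsilon\lambda}$, which is the claim.
\end{proof}

Spread measures are easy to find. If $\sigma$ is a probability measure on a subgroup $V$, and $W$ is a coset in $V$ maximising $\sigma(W)|W|^{-\lambda}$, then
\begin{equation}\label{eqn.max}
\sigma(W) \geq (|W|/|V|)^\lambda \text{ and } \sigma(\cdot\,|\,W) \text{ is $\lambda$-spread on }W.
\end{equation}
(This way of passing to a spread measure is well known; see for example \cite{alwz,kelmek}.) In the next proof it repairs the damage done by restricting to $S$, and the gain in Lemma \ref{lem.spread} keeps the repair cheap.

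\begin{proposition}\label{prop.grow}
Suppose that $G$ has exponent dividing $q$ and $|G| \leq 2^n$ where $n \geq 2$; $S \subset G$ is $K$-closed; and $\mu$ is a probability measure supported on $S$. Then there is a subgroup $V$ with
\begin{equation*}
\|\mu\|_V \geq K^{-O_q(\log n)} \text{ and } \|1_S \ast m_V\|_\infty \geq K^{-O_q(1)}.
\end{equation*}
\end{proposition}

\begin{proof}
Put $\lambda_0:=1/n$, $\lambda_{t+1}:=\min\{\frac{1}{2},(1+\epsilon/4)\lambda_t\}$ and $Q:=K^{17/\epsilon}$. We shall construct subgroups $V_0 \geq V_1 \geq \cdots$ and probability measures $\mu_t$ supported on $S$, with $\mu_t$ being $\lambda_t$-spread on a coset of $V_t$, such that
\begin{equation}\label{eqn.dom}
\mu_0 \leq 2\mu \text{ and } \mu_{t+1} \leq Q\mu_t^{(4)} \text{ for all }t \geq 0.
\end{equation}
We get $\mu_0$ by applying (\ref{eqn.max}) to $\mu$ on $G$, since $|G|^{-\lambda_0} \geq \frac{1}{2}$.

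Given $\mu_t$, let $\sigma:=\mu_t^{(4)}(\cdot\,|\,S)$. This is supported on $V_t$, and $\sigma \leq K\mu_t^{(4)}$ since $S$ is $K$-closed. Let $W$ be given by (\ref{eqn.max}) for $\sigma$, $V_t$ and $\lambda_{t+1}$; let $V_{t+1}$ be the subgroup of which $W$ is a coset; and put $\mu_{t+1}:=\sigma(\cdot\,|\,W)$. Write $I:=[V_t:V_{t+1}]$. Lemma \ref{lem.spread} applies to $\mu_t$ with $U=V_{t+1}$ and $\Delta=I^{1-\lambda_t}$, and since $\lambda_t \leq \frac{1}{2}$ it gives
\begin{equation*}
I^{-(1+\epsilon/4)\lambda_t} \leq \sigma(W) \leq 2KI^{-\lambda_t-\epsilon\lambda_t(1-\lambda_t)} \leq K^2I^{-(1+\epsilon/2)\lambda_t}.
\end{equation*}
Hence $I^{\lambda_t} \leq K^{8/\epsilon}$, and so $\sigma(W) \geq I^{-2\lambda_t}\geq K^{-16/\epsilon}$. This establishes (\ref{eqn.dom}).

Now let $\Delta_t:=|V_t|\|\mu_t\|_\infty$, so that $1 \leq \Delta_t \leq 2^n$. By (\ref{eqn.dom}) and Lemma \ref{lem.spread} with $U$ trivial we have $\Delta_{t+1} \leq 2Q\Delta_t^{1-\epsilon\lambda_t}$. There is $t_0=O(\epsilon^{-1}\log n)$ with $\lambda_{t_0}=\frac{1}{2}$, and then
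\begin{equation*}
\log \Delta_{t_0+s} \leq (1-\epsilon/2)^sn+2\epsilon^{-1}\log 2Q \text{ for all }s \geq 0.
\end{equation*}
It follows that $\Delta_t \leq K^{O_q(1)}$ for some $t=O_q(\log n)$; put $V:=V_t$. The support of $\mu_t$ is a subset of $S$ lying in one coset of $V$, and it has at least $|V|/\Delta_t$ elements, which gives the second conclusion. For the first, (\ref{eqn.quot}) and (\ref{eqn.dom}) give $1=\|\mu_t\|_V \leq 2Q^t\|\mu\|_V$.
\end{proof}

\section{Proof of Theorem \ref{thm.av}}\label{sec.av}

In this section and the next $G$ is finite, $f:=1_A$, and $\|\cdot\|$ is short for $\|\cdot\|_{A(G)}$. We write dual groups additively. Given $V \leq G$, $\xi \in \wh{V}$ and $g:G \rightarrow \C$, put
\begin{equation*}
g_\xi(x):=\E_{v \in V}{g(x+v)\overline{\xi(v)}}.
\end{equation*}
This is the part of the Fourier expansion of $g$ coming from the characters whose restriction to $V$ is $\xi$. Consequently
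\begin{equation}\label{eqn.parts}
g_0=g \ast m_V, \qquad \|g\|=\sum_{\xi}{\|g_\xi\|}, \qquad (gh)_\xi=\sum_{\xi'}{g_{\xi'}h_{\xi-\xi'}}.
\end{equation}

The first step is to show that if $A$ is sparse on every coset of $V$, then long products of the functions $f_\xi$ have small algebra norm. We use the Sauer-Shelah Lemma \cite{sau}: a family of sets which shatters no set of size greater than $d$ has at most $(s+1)^d$ traces on a set of size at most $s$.

\begin{lemma}\label{lem.vc}
Suppose that $\|f\| \leq M$; $V \leq G$ and $\alpha:=\|f \ast m_V\|_\infty$; and $r \geq 16M^4$. Then
\begin{equation*}
\|f_{\xi_1}\cdots f_{\xi_r}\| \leq \alpha(6M\alpha^{1/2})^r \text{ for all }\xi_1,\dots,\xi_r \in \wh{V}.
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that the translates of $A$ shatter a set $\{u_1,\dots,u_t\}$ of size $t$. For any signs $\sigma_1,\dots,\sigma_t$ there is $x \in G$ with
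\begin{equation*}
|\{i:\sigma_i=1\}|=\sum_i{\sigma_if(x+u_i)} \leq \int{\Big|\sum_i{\sigma_i\gamma(u_i)}\Big|d\nu(\gamma)}.
\end{equation*}
Averaging over the signs gives $t/2 \leq M\sqrt{t}$, and so $t \leq d:=4M^2$.

Put $s:=r+\lfloor r/\alpha\rfloor$, so that $r/\alpha \leq s$ and $s+1\leq 3r/\alpha$. Choose $v_1,\dots,v_s \in V$ independently and uniformly, and let $I_x:=\{i:x+v_i \in A\}$ for $x \in G$. Let $\mathcal{E}$ be the event that some $I_x$ contains $\{1,\dots,r\}$, and $\mathcal{E}'$ the event that some $I_x$ of size at most $3r$ does. The event $\mathcal{E}$ depends only on $v_1,\dots,v_r$, and for any fixed $x$ the expected number of $i>r$ in $I_x$ is at most $r$. Hence $\P(\mathcal{E}') \geq \P(\mathcal{E})/2$ by Markov's inequality.

On the other hand there are always at most $(s+1)^d$ distinct sets $I_x$. Applying a uniformly random permutation to the indices does not change the law of $(v_1,\dots,v_s)$, and it moves a given set of size at most $3r$ to a superset of $\{1,\dots,r\}$ with probability at most $(3r/s)^r$. Therefore
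\begin{equation*}
\P(\mathcal{E}) \leq 2(3r/\alpha)^d(3\alpha)^r \leq \alpha(6\alpha^{1/2})^r,
\end{equation*}
where the last inequality holds because $r \geq d^2 \geq 256$, so that $2(3r)^d \leq 2^r$ and $r-d \geq r/2+1$.

Finally, $f_{\xi_1}\cdots f_{\xi_r}$ is the expectation of the function $x \mapsto \prod_{i=1}^r{f(x+v_i)\overline{\xi_i(v_i)}}$. This function has norm at most $M^r$, and it is identically zero unless $\mathcal{E}$ occurs.
\end{proof}

The first paragraph above is the usual bound for the VC-dimension of a class with large margin, and the rest is the double sampling argument used for $\epsilon$-nets in \cite{hauwel}.

We should like to substitute the main terms of $f=\sum_\xi{f_\xi}$ into the identity $f=f^r$, but done directly this costs a factor of $M^r$. Instead we reach the $r$th power by repeated squaring, and truncate after each step so that the norm stays bounded.

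\begin{proof}[Proof of Theorem \ref{thm.av}]
Let $\alpha:=\|f \ast m_V\|_\infty$ and $N(g):=\max_\xi{\|g_\xi\|}$. By (\ref{eqn.parts}) we have $N(gh) \leq N(g)\|h\|$. For $j \geq 0$ put
\begin{equation*}
\eta_j:=6M^2\alpha^{1/2}(3M)^j \text{ and } \Xi_j:=\{\xi \in \wh{V}:\|f_\xi\|>\eta_j\},
\end{equation*}
and define
\begin{equation*}
e_0:=\sum_{\xi \in \Xi_0}{f_\xi} \text{ and } e_{j+1}:=\sum_{\xi \in \Xi_{j+1}}{(e_j^2)_\xi}.
\end{equation*}
We claim that $\|e_j\| \leq 2M$ and $N(f-e_j) \leq \eta_j$. This is clear for $j=0$. If it holds for $j$ then, since $f^2=f$,
\begin{equation*}
N(f-e_j^2)=N((f-e_j)(f+e_j)) \leq 3M\eta_j=\eta_{j+1}.
\end{equation*}
For $\xi \in \Xi_{j+1}$ it follows that $\|(e_j^2)_\xi\| \leq \|f_\xi\|+\eta_{j+1} \leq 2\|f_\xi\|$, and summing gives $\|e_{j+1}\| \leq 2M$. Moreover $(f-e_{j+1})_\xi$ is $(f-e_j^2)_\xi$ if $\xi \in \Xi_{j+1}$ and $f_\xi$ otherwise, and in either case it has norm at most $\eta_{j+1}$. The claim follows.

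A product $f_{\xi_1}\cdots f_{\xi_r}$ involves only characters restricting to $\xi_1+\dots+\xi_r$, so each truncation either keeps it or deletes it. By induction, $e_j$ is therefore the sum of the products $f_{\xi_1}\cdots f_{\xi_r}$ over some subset of $\Xi_0^r$, where $r=2^j$. Take $j$ minimal with $2^j \geq 16M^4$. Since $|\Xi_0| \leq M/\eta_0=(6M\alpha^{1/2})^{-1}$, Lemma \ref{lem.vc} gives $\|e_j\| \leq \alpha$. We conclude that
\begin{equation*}
\|f \ast m_V\| \leq N(f) \leq \eta_j+\alpha \leq M^{O(\log M)}\alpha^{1/2}. \qedhere
\end{equation*}
\end{proof}

\section{Proofs of Theorems \ref{thm.main} and \ref{thm.cover}}

Throughout this section $G$ is finite of exponent dividing $q$, and $f=1_A$ has $\|f\| \leq M$. We shall make repeated use of Lemma \ref{lem.flat} on the dual side, in the following form.

\begin{lemma}\label{lem.dual}
There is a constant $c \geq 1$, depending only on $q$, with the following property. Suppose that $V \leq G$; $R \geq 2$; and $w:\wh{V} \rightarrow [0,\infty)$ is non-zero with $\|w\|_1 \leq R$ and $\|w \ast w\|_2 \geq \|w\|_2/R$. Then there is $U \leq V$ such that
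\begin{equation*}
[V:U] \leq R^c\|w\|_2^{-2} \text{ and } w(\{\xi \in \wh{V}: \xi \text{ is trivial on }U\}) \geq R^{-c}.
\end{equation*}
\end{lemma}

\begin{proof}
Young's inequality gives $\|w\|_1 \geq 1/R$. Lemma \ref{lem.flat} applies to $\mu:=w/\|w\|_1$ with $L=R^4$ and $N=\|\mu\|_2^{-2} \leq R^2\|w\|_2^{-2}$. The resulting coset $W$ has $w(W) \geq R^{-4C_q-1}$, and it generates a subgroup of size at most $q|W| \leq qR^{30}\|w\|_2^{-2}$. Let $U$ be the annihilator of this subgroup.
\end{proof}

We fix this $c$, and call a subgroup $U$ \textbf{heavy} if $\|f \ast m_U\| \geq M^{-c}$. For $V \leq G$ define $w_V(\xi):=\|f_\xi\|$ for $\xi \in \wh{V}$. Thus $w_V$ records the masses which $\nu$ gives to the cosets of the annihilator $V^\perp$. It is an even function with $\|w_V\|_1 \leq M$, and $w_V \leq w_V \ast w_V$ by (\ref{eqn.parts}). Lemma \ref{lem.dual} therefore tells us that
\begin{equation}\label{eqn.heavy}
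\text{$V$ has a heavy subgroup of index at most } M^c\|w_V\|_2^{-2}.
\end{equation}
Note also that $\|w_V\|_2 \geq w_V(0)=\|f \ast m_V\|$.

Each heavy subgroup accounts for almost a unit of the mass of $\nu$, and this lets us merge them until at most $M$ remain.

\begin{lemma}\label{lem.merge}
Suppose that $V_1,\dots,V_N$ are heavy subgroups. Then there is a list of at most $M$ heavy subgroups such that each $V_i$ is covered by $M^{O_q(\log 2N)}$ cosets of one of them.
\end{lemma}

\begin{proof}
Put $\eta:=M^{-2c-9}$. Given a heavy subgroup $V$ write $w_V=w'+w''$, where $w'$ carries the values which are at least $\eta$. Then $\|w''\|_2 \leq (M\eta)^{1/2} \leq M^{-4}\|w_V\|_2$, and so
\begin{equation*}
\|w_V\|_2 \leq \|w_V \ast w_V\|_2 \leq \|w'\|_1\|w_V\|_2+M\|w''\|_2 \leq (\|w'\|_1+M^{-3})\|w_V\|_2.
\end{equation*}
Hence there is a union $\Xi(V)$ of at most $M/\eta$ cosets of $V^\perp$ with $\nu(\Xi(V)) \geq 1-M^{-3}$.

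Consider any $M+1$ heavy subgroups. The masses of their sets $\Xi(V)$ sum to at least $M+\frac{1}{2}$, whereas $\nu$ has mass at most $M$. It follows that two of them, $V$ and $V'$, have $\nu(\Xi(V) \cap \Xi(V')) \geq 1/(2M^2)$. This intersection is a union of at most $(M/\eta)^2$ cosets of $(V+V')^\perp$, so $\|w_{V+V'}\|_2 \geq M^{-O_q(1)}$. By (\ref{eqn.heavy}) there is a heavy subgroup $U$ of index $M^{O_q(1)}$ in $V+V'$, and both $V$ and $V'$ are covered by that many cosets of $U$.

Starting with our list, pair off entries in this way until at most $M$ are unpaired, and replace each pair by its subgroup $U$. The excess of the length of the list over $M$ is at least halved, and so after $O(\log 2N)$ such rounds we are done.
\end{proof}

We can now deal with groups that are not too large.

\begin{proposition}\label{prop.small}
Suppose that $|G| \leq 2^n$ for an integer $n \geq 2$. Then there is a list of at most $M$ heavy subgroups such that $A$ is covered by $M^{O_q(\log Mn)}$ of their cosets.
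\end{proposition}

\begin{proof}
Let $S$ be given by Proposition \ref{prop.closed}. Applying (\ref{eqn.S}) to the uniform measures on the cosets of a subgroup $V$ we get
\begin{equation*}
\|1_S \ast m_V\|_\infty \leq 2M^2(\nu \ast \nu)(V^\perp)=2M^2\|w_V\|_2^2.
\end{equation*}
Suppose that $X \subset A$ is non-empty, and apply Proposition \ref{prop.grow} to the uniform measure on $X$. By the last inequality and (\ref{eqn.heavy}), the resulting subgroup has a heavy subgroup of index $M^{O_q(1)}$. Thus some coset of a heavy subgroup contains a proportion $M^{-O_q(\log n)}$ of $X$. Since $|A| \leq 2^n$, removing such cosets one at a time shows that $A$ is covered by $(n+1)M^{O_q(\log n)}=M^{O_q(\log n)}$ cosets of heavy subgroups.

There may be too many subgroups here to apply Lemma \ref{lem.merge} directly, so we first apply it to a sample. Put $N:=Mn^2$, and let $K=M^{O_q(\log Mn)}$ be the number of cosets in that lemma. Say that an $M$-tuple of heavy subgroups \textbf{absorbs} $V$ if $V$ is covered by $K$ cosets of one of its entries. Every subgroup of $G$ is generated by $n$ elements, so there are at most $2^{n^2}$ subgroups and at most $2^N$ tuples.

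Let $\mathcal{V}$ be a non-empty set of heavy subgroups, and let $p$ be the largest proportion of $\mathcal{V}$ absorbed by a single tuple. By Lemma \ref{lem.merge}, for each sequence in $\mathcal{V}^N$ there is a tuple absorbing all of its terms. Hence $2^Np^N \geq 1$, that is $p \geq \frac{1}{2}$. Using this repeatedly, we find at most $n^2+1$ tuples which between them absorb every heavy subgroup. Applying Lemma \ref{lem.merge} to their entries, of which there are at most $M(n^2+1)$, gives the result.
\end{proof}

It remains to reduce to the case $n=M^{O_q(1)}$. For this we can afford exponential losses, and we adapt the iteration of Green and Sanders \cite{gs1}. The extra care is needed because Proposition \ref{prop.small} concerns sets and not integer-valued functions. Say that $H \leq G$ is \textbf{$\eta$-regular} if $w_H(\xi) \leq \eta$ for all $\xi \neq 0$; the trivial subgroup always is.

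\begin{lemma}\label{lem.reg}
Suppose that $0<\eta \leq 1/(8M)$.
\begin{enumerate}
\item The sum of two $\eta$-regular subgroups is $\eta$-regular.
\item If $H$ is $\eta$-regular then there is a union $B$ of cosets of $H$ with $\|f \ast m_H-1_B\| \leq 5M^2\eta$.
\item Every $V \leq G$ has an $\eta$-regular subgroup $H$ with $\log [V:H] \leq M^{O_q(1)}\log \eta^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-trivial character $\xi$ of $H+H'$ is non-trivial on one of the summands, say $H$, and $w_{H+H'}(\xi) \leq w_H(\xi|_H)$. This gives (1).

For any $H \leq G$ put $Y:=f \ast m_H$ and $D:=Y-Y^2$, and let $w$ be $w_H$ with its value at $0$ replaced by zero. Since $f^2=f$, (\ref{eqn.parts}) gives $D=\sum_{\xi \neq 0}{f_\xi f_{-\xi}}$. We have
\begin{equation*}
(1-2Y)^2=1-4D \text{ and } \|D\| \leq \|w\|_2^2.
\end{equation*}
If $H$ is $\eta$-regular then $\|4D\| \leq 4M\eta \leq \frac{1}{2}$, and the binomial series gives $\|(1-4D)^{-1/2}-1\| \leq 4M\eta$. The function $(2Y-1)(1-4D)^{-1/2}$ is constant on cosets of $H$ and has square $1$, so it equals $2\cdot 1_B-1$ for some union of cosets $B$. Then $\|Y-1_B\| \leq 2M(2M+1)\eta$, and (2) follows.

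For (3) we first show that, for every $H$,
\begin{equation}\label{eqn.nonconst}
\|w \ast w\|_2 \geq \|w\|_2/(5M).
\end{equation}
If $\|w\|_2^2 \geq \frac{1}{8}$ this holds because $w \ast w(0)=\|w\|_2^2$. Otherwise $\|4D\| \leq \frac{1}{2}$. For $\xi \neq 0$ we have $(1-2Y)f_\xi=\sum_{\xi' \neq 0,\xi}{f_{\xi'}f_{\xi-\xi'}}$ by (\ref{eqn.parts}), and multiplying by $1-2Y$ gives
\begin{equation*}
\tfrac{1}{2}w(\xi) \leq \|(1-4D)f_\xi\| \leq (2M+1)w \ast w(\xi).
\end{equation*}
Again (\ref{eqn.nonconst}) follows.

If $H$ is not $\eta$-regular then $\|w\|_2>\eta$, and Lemma \ref{lem.dual} gives $H' \leq H$ with
\begin{equation*}
[H:H'] \leq (5M)^c\eta^{-2} \text{ and } \|f \ast m_{H'}\| \geq \|f \ast m_H\|+(5M)^{-c}.
\end{equation*}
Starting from $H=V$ this step can be taken at most $M(5M)^c$ times, and (3) is proved.
\end{proof}

Parts (2) and (3) may be compared with \cite[Proposition 4.1]{osw}, where $f \ast m_H$ is made almost integer-valued in the uniform norm.

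A subset of an Abelian group is \textbf{dissociated} if its subsets have distinct sums. We shall bound the size of such sets in a standard way (compare \cite[\S5]{bed}), using the following inequality.

\begin{theorem}[Rudin's Inequality, {\cite[Lemma 4.33]{taovu}}]\label{thm.rud}
Suppose that $Z$ is a finite Abelian group, $\psi:Z \rightarrow \C$ has dissociated support, and $p \geq 2$. Then $\|\wh{\psi}\|_{L_p(\wh{Z})} =O(\sqrt{p}\,\|\psi\|_2)$.
\end{theorem}

\begin{proposition}\label{prop.reduce}
There is $J \leq 2M$, and for each $1 \leq j \leq J$ there are subgroups $H_j \leq G_j \leq G$ and a union $B_j \subset G_j$ of cosets of $H_j$, such that $A \subset B_1 \cup \dots \cup B_J$,
\begin{equation*}
\log [G_j:H_j] \leq M^{O_q(1)} \text{ and } \|1_{B_j}-1_{G_j}\cdot(f \ast m_{H_j})\| \leq \tfrac{1}{2}(2M)^{-c}.
\end{equation*}
\end{proposition}

\begin{proof}
Put $\theta:=\frac{1}{8}(2M)^{-c}$, so that $(2M+1)\theta<\frac{1}{4}$, and let `regular' mean $\eta$-regular for $\eta:=4^{-M}\theta/(5M^2)$. Let $r_1:=f$. If $\|r_j\| \geq \frac{1}{2}$ then let $H_j$ be a regular subgroup of greatest size subject to $\|r_j \ast m_{H_j}\| \geq \frac{1}{2}$, and put
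\begin{equation*}
g_j:=r_j \ast m_{H_j} \text{ and } r_{j+1}:=r_j-g_j.
\end{equation*}
Since $\|r_{j+1}\|=\|r_j\|-\|g_j\|$, the process stops with $\|r_{J+1}\|<\frac{1}{2}$ for some $J \leq 2M$.

If $H$ is regular and $j \leq J+1$, then $r_j \ast m_H$ is a signed sum of $2^{j-1} \leq 4^M$ functions $f \ast m_{H'}$, where $H'$ is the sum of $H$ and some of $H_1,\dots,H_{j-1}$. By Lemma \ref{lem.reg} it is within $\theta$, in norm, of an integer-valued function which is constant on cosets of $H$. A non-zero integer-valued function has norm at least $1$, and so
\begin{equation}\label{eqn.gap}
\|r_j \ast m_H\| \leq \theta \text{ or } \|r_j \ast m_H\| \geq \tfrac{1}{2}.
\end{equation}
In particular $\|r_{J+1}\| \leq \theta$. Let $z_j$ be the integer-valued function within $\theta$ of $g_j$. Its support $X_j$ is a non-empty union of cosets of $H_j$; let $G_j$ be the group that it generates. Let $B_j$ be the intersection of $G_j$ with the set given by Lemma \ref{lem.reg}(2) for $H_j$. Since $\|1_{G_j}\|=1$, the last inequality of the proposition holds, even with $\theta$ on the right.

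We check next that the sets $B_j$ cover $A$. Let $x \in A$. Since $f=g_1+\dots+g_J+r_{J+1}$ and $(J+1)\theta<1$, there is a least $j$ with $z_j(x) \neq 0$, and then $x \in G_j$. We have
\begin{equation*}
f \ast m_{H_j}=g_j+\sum_{i<j}{r_i \ast m_{H_i+H_j}}.
\end{equation*}
If $H_j \leq H_i$ then the $i$th summand is $g_i$, and $|g_i(x)| \leq \theta$ by the choice of $j$. If not, then $H_i+H_j$ is a regular subgroup larger than $H_i$, and the summand has norm at most $\theta$ by (\ref{eqn.gap}) and the choice of $H_i$. Hence $|f \ast m_{H_j}(x)| \geq 1-j\theta>\theta$, and so $x \in B_j$.

Finally we bound $[G_j:H_j]$. Let $w:=|\wh{z_j}|/|G|$, so that $\|w\|_1=\|z_j\| \leq 2M$. By Parseval's theorem and the fact that $z_j$ is integer-valued,
\begin{equation*}
\|w \ast w\|_2^2 \geq \E_{x \in G}{z_j(x)^4} \geq \E_{x \in G}{z_j(x)^2}=\|w\|_2^2 \geq |X_j|/|G|.
\end{equation*}
Lemma \ref{lem.dual} gives $V \leq G$ with $|X_j| \leq (2M)^c|V|$ and $\|z_j \ast m_V\| \geq 8\theta$. Let $H \leq V$ be given by Lemma \ref{lem.reg}(3). Then $\|r_j \ast m_H\| \geq \|g_j \ast m_V\| \geq 7\theta$, and so $|H| \leq |H_j|$ by (\ref{eqn.gap}) and the choice of $H_j$. Thus the number $s$ of cosets of $H_j$ in $X_j$ is at most $(2M)^c[V:H]$, whence $\log s \leq M^{O_q(1)}$.

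Regard $z_j$ as a function $z$ on $Z:=G/H_j$. This does not change its algebra norm, so $\|\wh{z}\|_{L_1(\wh{Z})} \leq 2M$ and $\|\wh{z}\|_{L_\infty(\wh{Z})} \leq 2Ms$. Let $I$ be a maximal dissociated subset of the support of $z$; it generates $G_j/H_j$. With $\psi:=1_I\sgn z$, $p:=2+\log s$ and $p'$ the conjugate index, Theorem \ref{thm.rud} gives
\begin{equation*}
|I| \leq \sum_{y \in Z}{z(y)\psi(y)} \leq \|\wh{z}\|_{L_{p'}(\wh{Z})}\|\wh{\psi}\|_{L_p(\wh{Z})} =O\big(Ms^{1/p}\sqrt{p|I|}\big).
\end{equation*}
Hence $|I| =O(M^2p)$, and since $[G_j:H_j] \leq q^{|I|}$ the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cover}]
Apply Proposition \ref{prop.reduce}, and discard any empty $B_j$. A function which is supported on $G_j$ and constant on cosets of $H_j$ has the same algebra norm on $G$ as on $G_j/H_j$. We may therefore apply Proposition \ref{prop.small} to the image of $B_j$ in $G_j/H_j$, with $2M$ in place of $M$ and $n=M^{O_q(1)}$. We find that $B_j$ is covered by $M^{O_q(\log M)}$ cosets of at most $2M$ subgroups $V$, each with $H_j \leq V \leq G_j$ and $\|1_{B_j} \ast m_V\| \geq (2M)^{-c}$. For such a $V$,
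\begin{equation*}
\|f \ast m_V\| \geq \|1_{G_j}\cdot (f \ast m_V)\|=\|(1_{G_j}\cdot(f \ast m_{H_j}))\ast m_V\| \geq \tfrac{1}{2}(2M)^{-c},
\end{equation*}
and so by (\ref{eqn.heavy}) it has a subgroup of index $M^{O_q(1)}$ which is heavy for $A$. This produces at most $4M^2$ heavy subgroups, and Lemma \ref{lem.merge} replaces them by heavy subgroups $V_1,\dots,V_l$, with $l \leq M$, such that $A$ is covered by $M^{O_q(\log M)}$ of their cosets.

By Theorem \ref{thm.av}, for each $i$ there is $x \in G$ such that $X:=(A-x) \cap V_i$ has size at least $M^{-O_q(\log M)}|V_i|$. Since $\|1_X\| \leq M$, H\"older's inequality gives $\|1_X \ast 1_X\|_2^2 \geq |X|^3/M^2$. Apply Lemma \ref{lem.flat} in $V_i$ to the uniform measure on $X$, with $N=|X|$ and $L=M^2$. We get a subgroup $U_i \leq V_i$ of size at most $M^{14}|X|$, one of whose cosets contains at least $M^{-2C_q}|X|$ points of $X$. This gives (1), and also $[V_i:U_i] \leq M^{O_q(\log M)}$, from which (2) follows.
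\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $U_1,\dots,U_l$ be given by Theorem \ref{thm.cover}, and let $W_i$ be a coset of $U_i$ with $a_i:=|A \cap W_i| \geq M^{-O_q(1)}|U_i|$. Let $P_i$ be the union of $W_i$ and those cosets of $U_i$ which are used in the cover, so that $|P_i+P_i| \leq M^{O_q(\log M)}|U_i|$.

We may suppose that $a_1 \leq \dots \leq a_l$, and can then choose, in turn, disjoint sets $D_i \subset A \cap W_i$ of size $\lfloor a_i/l\rfloor$. Since the $P_i$ cover $A$, there is a partition of $A$ into sets $A_i$ with $D_i \subset A_i \subset P_i$. If $A_i$ is not empty then $|A_i| \geq \max\{1,\lfloor a_i/l\rfloor\} \geq a_i/(2M)$, and so $|A_i+A_i| \leq M^{O_q(\log M)}|A_i|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.hom}]
The norm of the homomorphism is the largest norm of the image of a unit point mass, namely
\begin{equation*}
\max_{y \in H}{\E_{x \in G}{\Big|\sum_{\gamma \in \Sigma}{\gamma(x)\overline{\phi(\gamma)(y)}}\Big|}}.
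\end{equation*}
Replacing the maximum by an average gives the algebra norm of the indicator function of the graph of $\phi$, and so Theorem \ref{thm.cover} applies to this graph. Let $U$ be one of the resulting subgroups and $U':=U \cap (\{0\}\times \wh{H})$. A graph meets each coset of $U'$ at most once, so $|U'| \leq M^{O_q(1)}$ by (1). Intersecting $U$ with the kernels of at most $\log |U'|$ suitable characters gives a subgroup which meets $U'$ trivially, and has index at most $q^{\log |U'|}=M^{O_q(1)}$ in $U$. Its cosets are graphs of affine maps, and the result follows from (2).
\end{proof}

\section{Proof of Theorem \ref{thm.lat}}

In $\Z^d$ there are no finite subgroups to fill. Instead, the iteration of \S\ref{sec.comb} keeps flattening a measure which has no low-dimensional part, and this cannot continue for long inside a finite set.

\begin{proposition}\label{prop.lat}
Suppose that $S \subset \Z^d$ is $K$-closed with $|S| \leq 2^n$ for an integer $n \geq 2$, and $\mu$ is a probability measure supported on $S$. Then there is an affine subspace $W$ with
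\begin{equation*}
\dim W=O(\log K\log n) \text{ and } \mu(W) \geq K^{-O(\log n)}.
\end{equation*}
\end{proposition}

\begin{proof}
For a probability measure $\sigma$ and $\lambda \geq 1$ put
\begin{equation*}
\Psi(\sigma,\lambda):=\min_U{\left(\rk U+\lambda^{-1}\log \|\sigma\|_U^{-1}\right)},
\end{equation*}
where $U$ runs over the subgroups of $\Z^d$ with torsion-free quotient. Let $\beta:=1/(2C)$, with $C$ as in Lemma \ref{lem.flat}(2). We claim that
\begin{equation}\label{eqn.psi}
\Psi(\sigma,\lambda) \leq \Psi(\sigma^{(4)},\lambda+\beta)+\lambda^{-1}.
\end{equation}
Let $U$ attain the minimum on the right, and write that minimum as $\rk U+a$, so that $\|\sigma^{(4)}\|_U=2^{-(\lambda+\beta)a}$. If $\|\sigma\|_U \geq 2^{-\lambda a-1}$ then $U$ itself shows that (\ref{eqn.psi}) holds. If not, then by (\ref{eqn.quot}) we have $2^{\beta a}>2$, and Lemma \ref{lem.flat}(2) applies to the push-forward of $\sigma$ to $\Z^d/U$ with $N=2^{\lambda a}$ and $L=2^{\beta a}$. Pulling back gives a subgroup $U'$ with torsion-free quotient such that $\rk U' \leq \rk U+a/2$ and $\|\sigma\|_{U'} \geq 2^{-a/2}$. Hence $\Psi(\sigma,\lambda) \leq \rk U+a$, and the claim is proved.

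Put $\mu_0:=\mu$ and $\mu_{t+1}:=\mu_t^{(4)}(\cdot\,|\,S)$, so that $\mu_{t+1} \leq K\mu_t^{(4)}$. By (\ref{eqn.psi}),
\begin{equation*}
\Psi(\mu_t,1+\beta t) \leq \Psi(\mu_{t+1},1+\beta(t+1))+\frac{\log 2K}{1+\beta t}.
\end{equation*}
Since $\|\mu_n\|_\infty \geq 2^{-n}$, the trivial subgroup shows that $\Psi(\mu_n,1+\beta n) \leq 1/\beta$. Summing over $0 \leq t<n$ gives $\Psi(\mu,1)=O(\log K\log n)$, and the result follows.
\end{proof}

To bound the size of $A$ we use the solution of Littlewood's conjecture.

\begin{theorem}[Konyagin \cite{kon}; McGehee, Pigno and Smith \cite{mps}]\label{thm.little}
Suppose that $A \subset \Z^d$ is finite and non-empty. Then $\log |A|=O(\|1_A\|_{A(\Z^d)})$.
\end{theorem}

This is usually stated for $d=1$. The general case follows, with the same constant, on applying it to the image of $A$ under $x \mapsto x_1+bx_2+\dots+b^{d-1}x_d$ and letting $b \rightarrow \infty$.

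\begin{proof}[Proof of Theorem \ref{thm.lat}]
By Proposition \ref{prop.closed} and Theorem \ref{thm.little}, $A$ lies in an $M^{40}$-closed set of size at most $2^n$, where $n=O(M)$. By Proposition \ref{prop.lat}, every non-empty subset of $A$ has a proportion $M^{-O(\log M)}$ of its points in an affine subspace of dimension $O(\log^2M)$. Removing such subspaces one at a time exhausts $A$ in at most $(n+1)M^{O(\log M)}=M^{O(\log M)}$ steps.
\end{proof}

\end{document}
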